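\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,vlined,linesnumbered,noend]{algorithm2e}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\DontPrintSemicolon

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\OPT}{\mathrm{OPT}}
\DeclareMathOperator{\Tr}{Tr}

\title{Nearly Optimal Width-Independent Parallel Algorithms\\ for Positive Semidefinite Programming}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the number of iterations needed to approximate a positive semidefinite program within a factor $1+\eps$. For $n$ constraint matrices of dimension $m$, we give a deterministic parallel algorithm with $O(\eps^{-1}\log^2(nm/\eps))$ iterations. Each iteration takes the inner products of the constraint matrices with two matrix exponentials. The best earlier bound was quadratic in $1/\eps$, and ours is within one logarithmic factor of a known oracle lower bound.

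We then consider adding covering constraints. With linear covering constraints, $\Ot(1/\eps)$ iterations still suffice, which is new even for mixed packing and covering linear programs. With a matrix covering constraint, no algorithm of polylogarithmic depth achieves even a constant factor, unless every problem in $\mathsf{P}$ can be solved in polylogarithmic space.
\end{abstract}

\section{Introduction}

General linear and semidefinite programs (LPs and SDPs) are $\mathsf{P}$-hard to approximate, so fast parallel algorithms for them need additional structure. Positivity is one such structure. Luby and Nisan~\cite{LN93} showed that positive LPs can be approximated in a number of iterations that is polynomial in $1/\eps$ and in the logarithm of the dimensions. Their bound does not involve the magnitudes of the entries, and such algorithms are called \emph{width-independent}. Jain and Yao~\cite{JY11} obtained the same kind of guarantee for positive SDPs.

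A positive SDP in primal form is
\begin{equation}\label{eq:primal}
\text{minimize } C\bullet Y \quad\text{subject to}\quad A_i\bullet Y\ge b_i\ \ (i=1,\dots,n),\qquad Y\succeq 0,
\end{equation}
where $C,A_1,\dots,A_n$ are $m\times m$ positive semidefinite (PSD) matrices and $b_i\ge 0$. Peng, Tangwongsan and Zhang~\cite{PTZ} approximate it in $O(\eps^{-3}\log^3 n)$ iterations. Their primitive is the computation of $A_i\bullet\exp(\Phi)$ for all $i$, where $\Phi$ is a nonnegative combination of the $A_i$. We use the same primitive. An \emph{iteration} will mean two calls to it, together with elementary vector operations.

\begin{theorem}[Main Theorem]\label{thm:main}
There is a deterministic algorithm that, given a positive SDP and $0<\eps<1$, returns feasible primal and dual solutions whose values are within a factor $1+\eps$ of each other, in
\[
O\!\left(\frac{\log(nm)\,\log(nm/\eps)}{\eps}\right)
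\]
iterations.
\end{theorem}

The dependence on $\eps$ is essentially the best possible. Diakonikolas and Kornowski~\cite{DK26} proved that a deterministic algorithm which accesses a positive LP through left and right matrix--vector products needs $\Omega(\eps^{-1}\log(1/\eps))$ products, on instances with $m=n=\mathrm{poly}(1/\eps)$. When the $A_i$ are diagonal, each of our iterations makes $O(1)$ such products. In this model, Theorem~\ref{thm:main} is therefore optimal up to one logarithmic factor.

The dual of~\eqref{eq:primal} has a single matrix packing constraint. The conclusion of~\cite{PTZ} asks whether width-independent algorithms extend to programs that also have covering constraints. The answer depends on the kind of covering constraint. For linear ones it is yes, with the same dependence on $\eps$.

\begin{theorem}\label{thm:mixed}
There is a deterministic algorithm that, given $m\times m$ PSD matrices $A_1,\dots,A_n$, a nonnegative matrix $B\in\R^{r\times n}$ and $0<\eps<1$, runs for $O(\eps^{-1}\log^5(nmr/\eps))$ iterations and returns one of the following:
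\begin{enumerate}
\item a vector $x\ge0$ with $\sum_i x_iA_i\preceq(1+\eps)I$ and $Bx\ge(1-\eps)\one$;
\item a certificate that no $x\ge 0$ satisfies $\sum_i x_iA_i\preceq I$ and $Bx\ge\one$.
\end{enumerate}
Each iteration may also use work linear in the number of nonzeros of $B$, in logarithmic depth.
\end{theorem}

For matrix covering constraints the answer is no, under a standard complexity assumption. This holds even when the packing side is the single inequality $\one^\top x\le\lambda$. Call
\begin{equation}\label{eq:matcover}
\text{minimize } \one^\top x\quad\text{subject to}\quad \sum_j x_jB_j\succeq I,\qquad x\ge 0,
\end{equation}
with PSD matrices $B_j$, a \emph{matrix covering program}. Its size $N$ is the total number of entries of the $B_j$.

\begin{theorem}\label{thm:hard}
Fix $0<\delta<1$ and a language in $\mathsf{P}$. There is a polylogarithmic-space algorithm that maps each input to a feasible matrix covering program and a threshold $\lambda$, with the following properties. The size $N$ is quasi-polynomial in the input length, and all entries are integers of magnitude at most $N$. The optimum is at most $\lambda$ if the input is in the language, and exceeds $2^{(\log_2 N)^{1-\delta}}\lambda$ otherwise.

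Hence no uniform circuit family of polylogarithmic depth approximates~\eqref{eq:matcover} within the factor $2^{(\log_2 N)^{1-\delta}}$, unless $\mathsf{P}\subseteq\mathsf{DSPACE}(\mathrm{polylog})$.
\end{theorem}

The hard instances have polynomially bounded entries, so the theorem also applies to algorithms whose depth is polylogarithmic in the width.

\subsection{Related Work}

The algorithm of Jain and Yao~\cite{JY11} takes $\Ot(\eps^{-13})$ iterations. Allen-Zhu, Lee and Orecchia~\cite{ALO16} and Peng, Tangwongsan and Zhang~\cite{PTZ} reduced this to $\Ot(\eps^{-3})$, and both papers point to the bucketing method of~\cite{WMMR15} as a way to reach $\Ot(\eps^{-2})$. The Schatten-norm solver of Jambulapati, Li and Tian~\cite{JLT20} gives $O(\eps^{-2}\log m\log(nm/\eps))$ iterations, which is the best earlier bound we know.

For positive LPs, the bound $\Ot(\eps^{-2})$~\cite{WMMR15,MRWZ16} stood until Diakonikolas and Kornowski~\cite{DK26} recently obtained $O(\eps^{-1}\log n\log(nm/\eps))$. Theirs is the work closest to Theorem~\ref{thm:main}. They run a variant of mirror-prox on an entrywise logarithm of the constraints, with a regularizer defined through a coupling matrix. Our algorithm is different, and it does not need the matrices to commute.

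Mixed packing and covering LPs were solved in $\Ot(\eps^{-4})$ iterations by Young~\cite{You01} and in $\Ot(\eps^{-3})$ by Mahoney, Rao, Wang and Zhang~\cite{MRWZ16}. According to~\cite{DK26}, no known algorithm for them has depth below $\eps^{-2}$. The class in Theorem~\ref{thm:mixed} was introduced by Jain and Yao~\cite{JY12}, whose analysis uses a monotonicity property that fails for matrices (see~\cite{ALO16}). Jambulapati, Lee, Li, Padmanabhan and Tian~\cite{JLLPT20} announced a solver with matrix constraints on both sides. Their arXiv version retracts the iteration bound and poses the question as open, and it was still listed as open in~\cite[\S5.5.1]{Ovs26}. Theorems~\ref{thm:mixed} and~\ref{thm:hard} answer it.

We use several known ideas. The clipped multiplicative step is due to Allen-Zhu and Orecchia~\cite{AO15}. The second-order estimate in Lemma~\ref{lem:step} is of the kind used in~\cite{JLLPT20}. An exponent made of accumulated residuals plus an extra multiple of the latest one occurs in the exponential multiplier method~\cite{TB93} and in optimistic mirror descent~\cite{RS13}. Splitting a covering row into shares, one for each variable, also underlies the coupling in~\cite{DK26}. Our reduction uses reversible computation~\cite{Ben73,BC92} and low-degree extensions as in~\cite{GKR15}. Kalai, Raz and Regev~\cite{KRR16} derived related quasi-polynomial hardness results for general LPs from no-signaling proofs.

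\subsection{Overview}

\paragraph{Intuition.}
Write $\cA(x)=\sum_i x_iA_i$. Earlier solvers enforce $\cA(x)\preceq I$ by an exponential penalty of steepness about $\eps^{-1}\log m$. The step size can be at most the inverse of the steepness, and this costs a factor $1/\eps$. We use only logarithmic steepness, and we add the sum of all past residuals $\cA(x)-I$ to the exponent. Single iterates may then be infeasible, but their average is nearly feasible. A second exponential, without the past residuals, keeps every iterate below $3I$. This is what makes steps of size $1/\log(nm/\eps)$ safe. We never compare $A_i\bullet\exp(\Phi)$ between two iterations, so the failure of monotonicity plays no role.

For Theorem~\ref{thm:mixed} we think of $x_i$ as the price of a good. Each covering row buys the goods it contains, in fixed proportions, and its wealth grows exponentially if it is undercovered on average. The packing constraint acts as the seller, and its wealth grows exponentially if it is violated on average. Large total wealth yields a certificate of infeasibility.

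For Theorem~\ref{thm:hard}, a matrix covering constraint can express that a vector is a signed combination of given vectors with small $\ell_1$ norm. We encode a reversible computation by vectors that describe its local steps. The correct final state is reached by a short combination, and a wrong one is not.

\paragraph{Work and Depth.}
As in~\cite{PTZ}, factorized input allows nearly-linear work. The following bounds improve the $\Ot(\eps^{-6}(n+m+q))$ work and $\Ot(\eps^{-4})$ depth obtained there.

\begin{corollary}\label{cor:work}
Suppose the normalized program~\eqref{eq:pair} is given as $A_i=Q_iQ_i^\top$, with $q$ nonzeros in all the $Q_i$. With high probability, a pair of solutions as in Theorem~\ref{thm:main} can be computed in $\Ot(\eps^{-3.5}(n+m+q))$ work and $\Ot(\eps^{-1.5})$ depth. The matrix solution is returned in factorized form.
\end{corollary}

\section{Background and Notation}

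The notation $\Ot$ hides factors polylogarithmic in the input size and $1/\eps$. Logarithms inside asymptotic bounds are understood to be at least $1$. Our upper bounds count operations on real numbers.

\subsection{Linear Algebraic Notation}

For symmetric matrices, $A\bullet B=\Tr(AB)$, and $A\preceq B$ means that $B-A$ is PSD. The entrywise product of vectors is $x\circ y$. We use two standard facts~\cite{Bha97}. The first is the Golden--Thompson inequality $\Tr e^{H+E}\le e^H\bullet e^E$. The second is that $H\mapsto\Tr e^H$ is convex with gradient $e^H$, so
\begin{equation}\label{eq:convex}
\Tr e^{H}-\Tr e^{H'}\le e^{H}\bullet(H-H').
\end{equation}
Both of our algorithms rely on the following estimate for a multiplicative step.

\begin{lemma}\label{lem:step}
Let $x\ge0$ and $\cA(x)\preceq\rho I$, and let $|\delta_i|\le1/\rho$ for all $i$. For every symmetric $H$,
\[
\Tr\exp\bigl(H+\cA(x\circ\delta)\bigr)\le\Tr e^H+\sum_i x_i\,(A_i\bullet e^H)\,(\delta_i+\rho\delta_i^2).
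\]
\end{lemma}

\begin{proof}
Let $E=\cA(x\circ\delta)$ and $E'=\cA(x\circ\delta\circ\delta)$. Since $-I\preceq E\preceq I$, we have $e^E\preceq I+E+E^2$. By Cauchy--Schwarz, all vectors $u,v$ satisfy
\[
u^\top Ev=\sum_i x_i\delta_i\,u^\top A_iv\le\bigl(u^\top\cA(x)u\bigr)^{1/2}\bigl(v^\top E'v\bigr)^{1/2}.
\]
Taking $u=Ev$ gives $\|Ev\|^2\le\rho\,v^\top E'v$, that is, $E^2\preceq\rho E'$. Now apply Golden--Thompson.
\end{proof}

\subsection{Reduction to Normalized Form}

We use the normalization of~\cite{JY11,PTZ}. Discard the constraints with $b_i=0$. Also discard those whose $A_i$ is not supported on the range of $C$, since adding a multiple of the projector onto $\ker C$ satisfies them at no cost. Restrict to the range of $C$ and replace $A_i$ by $C^{-1/2}A_iC^{-1/2}/b_i$. The program and its dual become
\begin{equation}\label{eq:pair}
\min\{\Tr Y:\ A_i\bullet Y\ge1\ \forall i,\ Y\succeq0\},\qquad
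\max\{\|x\|_1:\ \cA(x)\preceq I,\ x\ge0\}.
\end{equation}
If some $A_i$ is zero, the primal is infeasible. Otherwise we scale all matrices by a common factor so that $\min_i\Tr A_i=1$. Let $\OPT$ be the dual optimum. A suitable unit vector is dual feasible and $Y=I$ is primal feasible, so $1\le\OPT\le m$. No binary search will be needed.

\section{Solving Positive SDPs}

In this section we analyze Algorithm~\ref{alg:pure}. To prepare for Section~\ref{sec:exp}, the algorithm may replace its matrix $Y^{(t)}$ by any PSD matrix $\widetilde Y^{(t)}$ with
\begin{equation}\label{eq:approx}
\bigl|A_i\bullet Y^{(t)}-A_i\bullet\widetilde Y^{(t)}\bigr|\le\eps\,A_i\bullet\widetilde Y^{(t)}\ \ \text{for all }i,
\qquad \Tr\widetilde Y^{(t)}\le(1+\eps)\Tr Y^{(t)}.
\end{equation}
For Theorem~\ref{thm:main}, take $\widetilde Y^{(t)}=Y^{(t)}$.

\begin{theorem}\label{thm:pure}
For $0<\eps\le1/100$, Algorithm~\ref{alg:pure} returns feasible solutions $\widehat Y$ and $\widehat x$ of~\eqref{eq:pair} with $\Tr\widehat Y\le(1+O(\eps))\|\widehat x\|_1$.
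\end{theorem}

\begin{algorithm}[ht]
\caption{Positive SDP solver}\label{alg:pure}
Let $K=nm/\eps$, $\ \beta=5\ln K$, $\ \eta=\frac1{12\beta}$, $\ \gamma=\frac1{24}$, $\ T=\bigl\lceil\frac{\ln(3nm)}{\eta\eps}\bigr\rceil$\;
$x_i^{(1)}\gets 1/(n\Tr A_i)$ for all $i$, and $\Sigma^{(0)}\gets0$\;
\For{$t=1,\dots,T$}{
$\Sigma^{(t)}\gets\Sigma^{(t-1)}+\cA(x^{(t)})-I$\;
$G^{(t)}\gets\beta\,(\cA(x^{(t)})-2I)$ and $H^{(t)}\gets G^{(t)}+\gamma\Sigma^{(t)}$\;
$Y^{(t)}\gets\exp(G^{(t)})+\exp(H^{(t)})$\;
$\xi_i^{(t)}\gets\max\{1-A_i\bullet\widetilde Y^{(t)},\,-1\}$ and $x_i^{(t+1)}\gets x_i^{(t)}\exp(\eta\xi_i^{(t)})$ for all $i$\;
}
\Return $\widehat x=\frac1{(1+6\eps)T}\sum_{t=1}^T x^{(t)}$ and $\widehat Y=\frac1{(1-\eps)T}\sum_{t=1}^T\widetilde Y^{(t)}$\;
\end{algorithm}

Up to multiples of $I$, the matrices $G^{(t)}$ and $H^{(t)}$ are nonnegative combinations of the $A_i$, so each pass through the loop is one iteration. We define $G^{(T+1)}$ by the same formula. Since $K\ge100$ and $T\le61\eps^{-1}\ln^2K$, the parameters satisfy
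\begin{equation}\label{eq:params}
\eta\le\frac1{100},\qquad \frac1\eta\le\eps T,\qquad mT\le K^3,\qquad e^\beta=K^5.
\end{equation}

Within a fixed iteration $t$ we drop superscripts and write
\[
a_i=A_i\bullet Y^{(t)},\qquad \tilde a_i=A_i\bullet\widetilde Y^{(t)},\qquad d_i=\frac{e^{\eta\xi_i}-1}{\eta},\qquad \psi_i=d_i+\frac{d_i^2}4.
\]
Thus $x_i^{(t+1)}=x_i(1+\eta d_i)$. As $|\xi_i|\le1$, we have $|d_i-\xi_i|\le\eta\xi_i^2$. In particular $d_i$ and $\psi_i$ have the sign of $\xi_i$, and $|\psi_i|\le1.3$. Also $G^{(t+1)}-G^{(t)}=\cA(x\circ d/12)$. So whenever $\cA(x^{(t)})\preceq3I$, Lemma~\ref{lem:step} with $\rho=3$ gives, for every symmetric $H$,
\begin{equation}\label{eq:move}
\Tr\exp\bigl(H+G^{(t+1)}-G^{(t)}\bigr)\le\Tr e^H+\frac1{12}\sum_i x_i\,(A_i\bullet e^H)\,\psi_i .
\end{equation}

\subsection*{Bounding the Spectrum}

\begin{lemma}[Spectrum Bound]\label{lem:spec}
For $t=1,\dots,T+1$ we have $\cA(x^{(t)})\preceq3I$. Consequently $\|x^{(t)}\|_1\le3\,\OPT\le3m$.
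\end{lemma}

\begin{proof}
We show by induction that $\Tr\exp(G^{(t)})\le mt$. This is at most $e^\beta$ by~\eqref{eq:params}, so it implies $G^{(t)}\preceq\beta I$, which is the claim.

For $t=1$, each $x_i^{(1)}A_i\preceq I/n$, so $\Tr\exp(G^{(1)})\le me^{-\beta}$. For the inductive step, apply~\eqref{eq:move} with $H=G^{(t)}$. Coordinates with $\xi_i\le0$ contribute nonpositive terms. If $\xi_i>0$, then $\tilde a_i<1$, so $A_i\bullet\exp(G^{(t)})\le a_i\le1.01$. The trace therefore grows by at most $\frac1{12}\cdot1.01\cdot1.3\cdot3m\le m$.
\end{proof}

\subsection*{Bounding the Duality Gap}

Our potential is evaluated after $x$ has moved but before the next residual is added:
\[
\Phi_t=\Tr\exp\bigl(G^{(t+1)}\bigr)+\Tr\exp\bigl(G^{(t+1)}+\gamma\Sigma^{(t)}\bigr),\qquad t=0,\dots,T.
\]

\begin{lemma}[Potential Bound]\label{lem:pot}
For $t=0,\dots,T$,
\[
\frac{\Phi_t}\gamma+\sum_{s=1}^t\Tr Y^{(s)}\le(1+8\eps)\sum_{s=1}^t\|x^{(s)}\|_1+4\eps T\cdot\OPT .
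\]
In particular, $\Phi_t\le e^\beta$.
\end{lemma}

The proof rests on two claims, which we verify afterwards. The first accounts for adding the residual. The second is a scalar inequality showing that the move of $x$ pays for this.

\begin{claim}\label{cl:residual}
In iteration $t$, $\ \Tr Y^{(t)}-\Phi_{t-1}\le\gamma\bigl(\sum_i x_ia_i-\Tr Y^{(t)}+me^{-\beta}\bigr)$.
\end{claim}

\begin{claim}\label{cl:scalar}
In every iteration and for every $i$, $\ a_i(1+2\psi_i)\le1+8\eps+d_i$.
\end{claim}

\begin{proof}[Proof of Lemma~\ref{lem:pot}]
Apply~\eqref{eq:move} with $H=G^{(t)}$ and with $H=H^{(t)}$, and add. Since $\frac1{12}=2\gamma$, this gives $\Phi_t-\Tr Y^{(t)}\le2\gamma\sum_i x_ia_i\psi_i$. Adding Claim~\ref{cl:residual} and then using Claim~\ref{cl:scalar},
\begin{align*}
\frac{\Phi_t-\Phi_{t-1}}\gamma+\Tr Y^{(t)}
&\le\sum_i x_ia_i(1+2\psi_i)+me^{-\beta}\\
&\le(1+8\eps)\|x^{(t)}\|_1+\frac{\|x^{(t+1)}\|_1-\|x^{(t)}\|_1}\eta+me^{-\beta}.
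\end{align*}
Sum this over the first $t$ iterations. The middle terms telescope to at most $3\,\OPT/\eta\le3\eps T\cdot\OPT$. As $\Phi_0\le2me^{-\beta}$, the remaining error is
\[
\Phi_0/\gamma+tme^{-\beta}\le(48+T)me^{-\beta}\le1\le\eps T\cdot\OPT
\]
by~\eqref{eq:params}. This proves the inequality. Its right side is at most $4mT$ by Lemma~\ref{lem:spec}, so $\Phi_t\le mT\le e^\beta$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{cl:residual}]
Let $M=\cA(x^{(t)})-I$. By~\eqref{eq:convex},
\[
\Tr Y^{(t)}-\Phi_{t-1}=\Tr\exp(H^{(t)})-\Tr\exp(H^{(t)}-\gamma M)\le\gamma\exp(H^{(t)})\bullet M .
\]
Next, $\exp(G^{(t)})\bullet M$ is the sum of $e^{\beta(\mu-2)}(\mu-1)$ over the eigenvalues $\mu\ge0$ of $\cA(x^{(t)})$. Each term is at least $-e^{-\beta}$. Hence $\exp(H^{(t)})\bullet M\le Y^{(t)}\bullet M+me^{-\beta}$. Finally, $Y^{(t)}\bullet M=\sum_i x_ia_i-\Tr Y^{(t)}$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{cl:scalar}]
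We drop the index $i$. Note that $1+2\psi=1+2d+d^2/2$.

If $\tilde a>2$, then $\xi=-1$ and $-1\le d\le-0.99$. So $1+2\psi<0\le1+d$, and the claim holds.

If $\tilde a\le2$, then $\tilde a=1-\xi$, and
\[
\tilde a(1+2\psi)-(1+d)=(d-\xi)-2\xi d+\frac{1-\xi}2\,d^2\le(0.01-1.98+1.03)\,\xi^2\le0 .
\]
By~\eqref{eq:approx}, replacing $\tilde a$ with $a$ changes the left side by at most $2\eps\cdot3.6\le8\eps$.
\end{proof}

What remains is to check feasibility and compare the two values.

\begin{proof}[Proof of Theorem~\ref{thm:pure}]
Let $\bar x=\frac1T\sum_{t=1}^T x^{(t)}$. Since $\Phi_T\le e^\beta$ and $G^{(T+1)}\succeq-2\beta I$, we have $\gamma\Sigma^{(T)}\preceq3\beta I$. Thus
\[
\cA(\bar x)-I\preceq\frac{72\beta}{T}\,I\preceq72\beta\eta\eps\,I=6\eps I,
\]
and $\widehat x$ is feasible.

Lemma~\ref{lem:spec} gives $x_i^{(T+1)}\Tr A_i\le3m$, so $x_i^{(T+1)}/x_i^{(1)}\le3nm$. Therefore
\[
\sum_{t=1}^T\bigl(1-A_i\bullet\widetilde Y^{(t)}\bigr)\le\sum_{t=1}^T\xi_i^{(t)}\le\frac{\ln(3nm)}\eta\le\eps T,
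\]
and $\widehat Y$ is feasible.

By Lemma~\ref{lem:pot} and~\eqref{eq:approx},
\[
\Tr\widehat Y\le\frac{1+\eps}{1-\eps}\Bigl((1+8\eps)(1+6\eps)\|\widehat x\|_1+4\eps\,\OPT\Bigr).
\]
Weak duality gives $\OPT\le\Tr\widehat Y$, and rearranging finishes the proof.
\end{proof}

Theorem~\ref{thm:main} follows by running the algorithm with $\eps$ divided by a large enough constant.

\section{Matrix Exponential Evaluation}\label{sec:exp}

We now produce $\widetilde Y^{(t)}$ cheaply. We sketch the exponentials as in~\cite{AK07,PTZ}, using the following polynomial in place of the Taylor series.

\begin{lemma}[\cite{SV14}]\label{lem:poly}
For $b>0$ and $0<\delta\le1/2$, there is a polynomial of degree $O\bigl(\sqrt{\max\{b,\log(1/\delta)\}\log(1/\delta)}\bigr)$ that is within $\delta$ of $e^{-z}$ on $[0,b]$.
\end{lemma}

\begin{proof}[Proof of Corollary~\ref{cor:work}]
Suppose~\eqref{eq:approx} held in the first $t-1$ iterations. The bounds $\Phi_{t-1}\le e^\beta$ and $\cA(x^{(t)})\preceq3I$ depend only on those iterations. They show that $G=G^{(t)}$ and $H=H^{(t)}$ have their eigenvalues in $[-2\beta-\gamma T,\ \beta+1]$. This interval has length $\Ot(1/\eps)$. By Lemma~\ref{lem:poly}, after a shift and a rescaling, some polynomial $h$ of degree $\Ot(\eps^{-1/2})$ is within $\eps e^{-\beta}/10$ of $e^{z/2}$ on it.

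For any matrix $Q$ with $m$ rows,
\[
QQ^\top\bullet Y^{(t)}=\|e^{G/2}Q\|_F^2+\|e^{H/2}Q\|_F^2\ge e^{-2\beta}\|Q\|_F^2 ,
\]
because $G\succeq-2\beta I$. By the triangle inequality, replacing the two exponentials with $h(G)$ and $h(H)$ changes the square root of this quantity by a factor within $1\pm\eps/7$.

Let $\Pi$ be a fresh normalized Gaussian matrix with $\Ot(\eps^{-2})$ rows, and set
\[
\widetilde Y^{(t)}=h(G)\,\Pi^\top\Pi\,h(G)+h(H)\,\Pi^\top\Pi\,h(H).
\]
By the Johnson--Lindenstrauss lemma~\cite{DG03}, with high probability $\Pi$ preserves the squared length of every column of $h(G)Q$ and $h(H)Q$ within a factor $1\pm\eps/3$, for all $Q\in\{I,Q_1,\dots,Q_n\}$. Then~\eqref{eq:approx} holds in iteration $t$. A union bound covers all iterations.

Multiplying a vector by $G$ or $H$ takes $O(n+m+q)$ work and logarithmic depth. So $\Pi h(G)$, $\Pi h(H)$ and all the numbers $A_i\bullet\widetilde Y^{(t)}$ take $\Ot(\eps^{-2.5}(n+m+q))$ work and $\Ot(\eps^{-1/2})$ depth. There are $\Ot(1/\eps)$ iterations.
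\end{proof}

\section{Adding Linear Covering Constraints}

This section proves Theorem~\ref{thm:mixed}. The certificate of infeasibility is a pair $Y\succeq0$, $z\ge0$ with
\begin{equation}\label{eq:cert}
(B^\top z)_i\le A_i\bullet Y\ \ \text{for all }i,\qquad \one^\top z>\Tr Y .
\end{equation}
Indeed, a feasible $x$ would give $\one^\top z\le z^\top Bx\le Y\bullet\cA(x)\le\Tr Y$.

If $A_i=0$, we make $x_i$ large and delete it, together with the rows of $B$ in which it appears. We then rescale each variable so that $\Tr A_i=1$. A zero row of $B$ gives a certificate at once, so we assume that every $J_k=\{i:B_{ki}>0\}$ is nonempty.

Let $p=1+\ln n$ and $\kappa=1/(40p)$. Let $T$ be the least positive integer for which
\[
U=r+m+T(2n+m)\quad\text{satisfies}\quad 1+\ln U\le\kappa\eps T .
\]
Then $U\ge\max\{n,m,40\}$, $\ \log U=O(\log(nmr/\eps))$, and $T=O(\eps^{-1}\log n\log U)$.

The algorithm alternates two steps. We state their guarantees now and prove them at the end of the section. The first describes how a covering row with holdings $u$ spends an amount $\sigma$ at prices $y$.

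\begin{lemma}[Covering Step]\label{lem:cover}
For a vector $u>0$ with at most $n$ coordinates, put
\[
\Psi(u)=\sum_i u_i^{-p},\qquad \pi_i=\frac{u_i^{-p-1}}{\sum_j u_j^{-p-1}},\qquad \sigma=\kappa\sum_i\pi_iu_i .
\]
Then $\sigma\le\min_i u_i$. For every $y>0$, the vector $u'_i=u_i+\sigma\pi_i/y_i-\sigma$ is positive, and
\[
\Psi(u')\le\Psi(u)\exp\bigl(-\kappa p\,(1-\|y\|_1)\bigr).
\]
\end{lemma}

The second finds prices at which supply meets demand, up to an additive constant.

\begin{lemma}[Packing Step]\label{lem:pack}
Let $\Lambda$ be symmetric with $\Tr e^\Lambda\le U$, and let $f\ge0$ with $\|f\|_1\le U$. Define
\[
Y(x)=\exp(\Lambda+\cA(x)-I)+\exp(\cA(x)-I).
\]
In $O(\log^3U)$ iterations one can find $x>0$ with $f_i\le x_i\,(A_i\bullet Y(x))\le f_i+2$ for all $i$.
\end{lemma}

\begin{algorithm}[ht]
\caption{Packing SDP with linear covering constraints}\label{alg:mixed}
$\Lambda^{(0)}\gets0$, and $u_{ki}\gets1$ for all rows $k$ and all $i\in J_k$\;
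\For{$t=1,\dots,T$}{
For each row $k$, compute $\sigma_k^{(t)}$ and $(\pi_{ki})_{i}$ from $(u_{ki})_{i\in J_k}$ as in Lemma~\ref{lem:cover}\;
$f_{ki}^{(t)}\gets\sigma_k^{(t)}\pi_{ki}$ for $i\in J_k$, and $f_i^{(t)}\gets\sum_{k:\,i\in J_k}f_{ki}^{(t)}$\;
Obtain $x^{(t)}$ and $Y^{(t)}=Y(x^{(t)})$ from Lemma~\ref{lem:pack}, applied to $\Lambda^{(t-1)}$ and $f^{(t)}$\;
$\Lambda^{(t)}\gets\Lambda^{(t-1)}+\cA(x^{(t)})-I$\;
$u_{ki}\gets u_{ki}+f_{ki}^{(t)}/(B_{ki}x_i^{(t)})-\sigma_k^{(t)}$ for all $k$ and $i\in J_k$\;
\If{$V_t:=\Tr\exp(\Lambda^{(t)})+\sum_k\min_i u_{ki}>U$}{
\Return $Y=\sum_{s\le t}Y^{(s)}$ and $z_k=\min_{i\in J_k}\sum_{s\le t}f_{ki}^{(s)}/(B_{ki}x_i^{(s)})$\;
}
}
\Return $\bar x=\frac1T\sum_{t=1}^T x^{(t)}$\;
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:mixed}]
Run Algorithm~\ref{alg:mixed}. Round $t$ starts with $V_{t-1}\le U$, where $V_0=m+r$. Also $\|f^{(t)}\|_1=\sum_k\sigma_k^{(t)}\le V_{t-1}$ by Lemma~\ref{lem:cover}. So Lemma~\ref{lem:pack} applies, and the total number of iterations is $O(T\log^3U)$, as claimed.

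Suppose the algorithm returns $(Y,z)$ in round $t$. For each $i$,
\[
(B^\top z)_i\le\sum_{s\le t}\frac{f_i^{(s)}}{x_i^{(s)}}\le\sum_{s\le t}A_i\bullet Y^{(s)}=A_i\bullet Y .
\]
Fix $s$ and let $M=\cA(x^{(s)})-I$. We have $e^M\bullet M\ge-m$. So~\eqref{eq:convex} and Lemma~\ref{lem:pack} give
\[
\Tr\exp(\Lambda^{(s)})-\Tr\exp(\Lambda^{(s-1)})\le Y^{(s)}\bullet M+m\le\sum_k\sigma_k^{(s)}+2n+m-\Tr Y^{(s)} .
\]
The update of $u$ gives $z_k=\min_i u_{ki}-1+\sum_{s\le t}\sigma_k^{(s)}$. Summing over $s$ and $k$,
\[
\one^\top z-\Tr Y\ge V_t-r-m-t(2n+m)\ge V_t-U>0 .
\]
Thus~\eqref{eq:cert} holds.

Otherwise $V_T\le U$. Then $T(\cA(\bar x)-I)=\Lambda^{(T)}\preceq(\ln U)I$, so $\cA(\bar x)\preceq(1+\eps)I$. For row $k$, apply Lemma~\ref{lem:cover} in each round with $y_i=B_{ki}x_i^{(t)}$. The initial value of $\Psi$ is at most $n\le e^p$, so the final holdings satisfy
\[
U\ge\min_i u_{ki}\ge\Psi\bigl((u_{ki})_i\bigr)^{-1/p}\ge e^{-1}\exp\bigl(\kappa T\,(1-(B\bar x)_k)\bigr).
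\]
Hence $1-(B\bar x)_k\le(1+\ln U)/(\kappa T)\le\eps$.
\end{proof}

We now prove the two steps.

\begin{proof}[Proof of Lemma~\ref{lem:cover}]
Let $Z=\sum_j u_j^{-p-1}$, so that $\sigma=\kappa\Psi(u)/Z$. H\"older's inequality gives $\Psi(u)\le n^{1/(p+1)}Z^{p/(p+1)}$. Therefore $\sigma\le e\kappa Z^{-1/(p+1)}\le e\kappa\min_i u_i$.

Let $v_i=\min\{\pi_i/y_i,3\}-1\in(-1,2]$ and $h_i=\sigma v_i/u_i$. Then $|h_i|\le2e\kappa\le1/(4p)$ and $u_i'\ge u_i(1+h_i)>0$. For $|h|\le1/(4p)$, Taylor's theorem gives $(1+h)^{-p}\le1-ph+3p^2h^2$. Since $3p\sigma/u_i\le1/4$ and $\sigma u_i^{-p-1}=\kappa\Psi(u)\pi_i$, we obtain
\[
(u_i')^{-p}\le u_i^{-p}-\kappa p\,\Psi(u)\,\pi_i\bigl(v_i-v_i^2/4\bigr).
\]
We claim that $v_i-v_i^2/4\ge1-y_i/\pi_i$. If $v_i=2$, the left side is $1$. Otherwise the right side equals $v_i-v_i^2/(1+v_i)$, and $0<1+v_i<3$. Summing over $i$ gives $\Psi(u')\le\Psi(u)\bigl(1-\kappa p(1-\|y\|_1)\bigr)$, which implies the lemma.
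\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:pack}]
Let $w_i=f_i+1$, so $\|w\|_1\le2U$. Let $\rho=1+3\ln U$ and $\tau=1/(2\rho)$. At a point $x$, write $a_i=A_i\bullet Y(x)$ and $\nu_i=x_ia_i$. Start from $x_i=1/n$. While $|w_i-\nu_i|>1$ for some $i$, update all coordinates by
\[
x_i\gets x_i\Bigl(1+\tau\,\frac{w_i-\nu_i}{w_i+\nu_i}\Bigr).
\]
The final point has the required property. To count the updates, let
\[
F(x)=\Tr Y(x)-\sum_i w_i\ln x_i,\qquad D(x)=\sum_i\frac{(w_i-\nu_i)^2}{w_i+\nu_i}.
\]

\emph{Boundedness.} Initially $\cA(x)\preceq I$, so $F\le2U+2U\ln U\le4U^2$. At any $x>0$, put $y=\Tr Y(x)$. Since $\mu\le e^{\mu-1}$ for all real $\mu$, we have $x_i\le\Tr\cA(x)\le y$. With $\ln y\le\sqrt y$, this gives $F(x)\ge y-2U\sqrt y$. So $F\ge-U^2$ everywhere. Moreover, $F(x)\le4U^2$ implies $y\le11U^2\le U^3$, and hence $\cA(x)\preceq\rho I$.

\emph{Descent.} Suppose $F(x)\le4U^2$, and write the update as $x_i\gets x_i(1+\delta_i)$. Apply Lemma~\ref{lem:step} to both exponentials, and use $-\ln(1+\delta_i)\le-\delta_i+\delta_i^2$. The change in $F$ is at most
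\[
\sum_i\Bigl((\nu_i-w_i)\delta_i+\rho(\nu_i+w_i)\delta_i^2\Bigr)=-\frac\tau2\,D(x).
\]
In particular, $F\le4U^2$ throughout.

\emph{Distance to the optimum.} We have $1/e\le a_i\le U^3$, because $Y(x)\succeq I/e$ and $\Tr A_i=1$. A coordinate decreases only when $\nu_i>w_i\ge1$, and then by a factor of at most $2$. So $x_i\ge U^{-3}/2$ throughout, and $w_i/\nu_i\le4eU^4\le U^5$.

The convex function $\Tr Y(\cdot)$ has gradient $a$ at $x$. Replace it by its tangent in $F$, and minimize over each coordinate. This gives
\[
F(x)-\inf F\le\sum_i\Bigl(\nu_i-w_i+w_i\ln\frac{w_i}{\nu_i}\Bigr).
\]
If $w_i\le2\nu_i$, the $i$th term is at most $(w_i-\nu_i)^2/\nu_i$, which is at most three times the $i$th term of $D$. If $w_i>2\nu_i$, it is at most $5w_i\ln U$, while the $i$th term of $D$ is at least $w_i/6$. Thus $F(x)-\inf F\le30\,(\ln U)\,D(x)$.

Each update therefore multiplies $F-\inf F$ by at most $1-\tau/(60\ln U)$. This gap starts at no more than $5U^2$. As long as the loop continues, $D\ge1/(5U)$, so by the descent bound the gap is at least $\tau/(10U)$. The loop thus ends after $O(\log^3U)$ updates.
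\end{proof}

When the $A_i$ are diagonal, an iteration takes linear work and logarithmic depth. So mixed packing and covering LPs with $q$ nonzeros can be solved in $\Ot(q/\eps)$ work and $\Ot(1/\eps)$ depth.

\section{Hardness of Matrix Covering Constraints}

This section proves Theorem~\ref{thm:hard}. We reduce from the value problem for NAND circuits, which is $\mathsf{P}$-complete under logspace reductions~\cite{GHR95}. A circuit has wires $0,\dots,s-1$. Their values are $\omega_0=0$ and $\omega_k=1-\omega_{k'}\omega_{k''}$, for given $k',k''<k$. The circuit \emph{accepts} if $\omega_{s-1}=1$. By padding, we may assume that $s$ is large. Let $\ell=\lceil\log_2s\rceil$, and let $p$ be a prime to be chosen later.

The main step is a gap for signed combinations of vectors.

\begin{lemma}\label{lem:gap}
From the circuit and $p$ one can compute, in space $O(\ell\log p)$, an integer $S=O(s\ell)$, a set $\Omega$, and vectors $d,v_1,\dots,v_M\in\{0,\pm1\}^\Omega$, where $|\Omega|,M\le p^{O(\ell)}$, such that the following hold.
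\begin{enumerate}
\item If the circuit accepts, then $d$ is the sum of $Sp^{\ell-1}$ of the $v_j$.
\item If it rejects, then some $\phi\in\{0,1\}^\Omega$ has $|\phi^\top d|=p^\ell$ and $|\phi^\top v_j|\le1$ for all $j$.
\end{enumerate}
\end{lemma}

We first derive the theorem, using the classical fact that $\ell_1$ minimization is a minimization over weights.

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Let $D=|\Omega|$ and $W=Sp^{\ell-1}$. In $\R\oplus\R^\Omega$, put $e_0=(1,0)$, $\ \hat v_0=(1,-Dd)$, and $\hat v_j=(0,Dv_j)$ for $j\ge1$. The program has the matrices
\[
B_j=\hat v_j\hat v_j^\top\quad(0\le j\le M),\qquad B_*=I-e_0e_0^\top .
\]
It is feasible because $B_0+B_*$ is positive definite. Its entries are integers of magnitude at most $D^2\le N$.

If the circuit accepts, then $e_0$ is the sum of $W+1$ of the $\hat v_j$. By Cauchy--Schwarz, $e_0e_0^\top\preceq(W+1)\sum_j B_j$, where the sum is over these indices. Give them weight $W+1$ and give $B_*$ weight $1$. This solution has value $(W+1)^2+1\le5W^2$, and we set $\lambda=5W^2$.

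If the circuit rejects, let $\psi=(\phi^\top d,\ \phi/D)$. Then $\psi^\top\hat v_0=0$, $\ |\psi^\top\hat v_j|\le1$ for $j\ge1$, and $\psi^\top B_*\psi\le1$. So every feasible $x$ satisfies
\[
\one^\top x\ge\psi^\top\Bigl(x_*B_*+\sum_j x_jB_j\Bigr)\psi\ge\|\psi\|^2\ge p^{2\ell}=\frac{p^2}{5S^2}\,\lambda .
\]

Fix an integer $g\ge\max\{2,1/\delta\}$, and let $p$ be the least prime exceeding $2^{\ell^g}$. It can be found in space $O(\ell^g)$ by trial division. Then $\log_2N=O(\ell^{g+1})$ and $(g+1)(1-\delta)<g$. So for large $s$,
\[
\frac{p^2}{5S^2}>2^{\ell^g}\ge2^{(\log_2N)^{1-\delta}} .
\]
The whole reduction runs in space $O(\ell^{g+1})$.

Finally, uniform circuits of polylogarithmic depth can be evaluated in polylogarithmic space~\cite{Bor77}, and $\log N$ is polylogarithmic in $s$. Composing such circuits with the reduction would put $\mathsf{P}$ in polylogarithmic space.
\end{proof}

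\begin{proof}[Proof of Lemma~\ref{lem:gap}]
We evaluate the circuit by a reversible program on polynomials, and then describe the steps of this program by vectors.

\emph{The program.} Let $\F=\F_p$. Identify each wire $k$ with its binary expansion in $\{0,1\}^\ell$. Let $\chi_k\in\F[\zeta_1,\dots,\zeta_\ell]$ be the multilinear polynomial that is $1$ at $k$ and $0$ on the rest of $\{0,1\}^\ell$. There are $c=\ell+4$ registers $R_0,\dots,R_\ell,X',X'',Z$. Each holds a polynomial and is initially zero. We use two kinds of instruction:
\begin{itemize}
\item a \emph{restriction} $R\gets R\pm R'|_{\zeta_j=b}$, where $R,R'$ are distinct registers and $b\in\{0,1\}$;
\item a \emph{gate} $R_0\gets R_0\pm(1-X'X'')\chi_k$.
\end{itemize}
With $2\ell+1$ restrictions we can add the constant $\pm R_0(i)$, for a wire $i$, to any of $X',X'',Z$. First execute $R_j\gets R_j+R_{j-1}|_{\zeta_j=i_j}$ for $j=1,\dots,\ell$, which makes $R_\ell$ the constant $R_0(i)$. Then add $\pm R_\ell|_{\zeta_1=0}$ to the target. Then undo the first $\ell$ instructions in reverse order, which returns $R_1,\dots,R_\ell$ to zero.

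The \emph{block} for wire $k$ adds $R_0(k')$ to $X'$ and $R_0(k'')$ to $X''$, executes the gate instruction for $k$, and then subtracts $R_0(k')$ from $X'$ and $R_0(k'')$ from $X''$. This returns $X'$ and $X''$ to zero, because $\chi_k$ vanishes at $k'$ and $k''$.

The program runs the blocks for $k=1,\dots,s-1$ with sign $+$, after which $R_0=\sum_k\omega_k\chi_k$. It then adds $R_0(s-1)$ to $Z$, and runs the blocks for $k=s-1,\dots,1$ with sign $-$. It has $S=O(s\ell)$ instructions, which depend only on the wiring. At the end $Z$ is the constant $\omega_{s-1}$, and all other registers are zero. Gates are executed only when $X'$ and $X''$ are constants, so the registers are always multilinear. Let $\mathbf R^t:\F^\ell\to\F^c$ list their values after $t$ instructions.

\emph{Views.} The \emph{direction} of an instruction is $j$ for a restriction in $\zeta_j$, and $1$ for a gate. A \emph{view} of instruction $t$ consists of an axis-parallel line $\cL\subseteq\F^\ell$ in its direction and an affine map $h:\cL\to\F^c$. The instruction can be executed on $h$ alone. For a restriction, the required value of $R'$ is read at the point of $\cL$ with $\zeta_j=b$. A gate acts separately at each point. Denote the resulting map by $\sigma_th:\cL\to\F^c$.

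By multilinearity, $h^*=\mathbf R^{t-1}|_{\cL}$ is a view, and $\sigma_th^*=\mathbf R^t|_{\cL}$. We call it the \emph{true} view on $\cL$. Let $\mathrm{agr}$ count the points of $\cL$ at which two maps agree. For every view $h$ on $\cL$,
\begin{equation}\label{eq:agree}
\bigl|\mathrm{agr}(\sigma_th,\sigma_th^*)-\mathrm{agr}(h,h^*)\bigr|\le1 .
\end{equation}
Indeed, a gate applies a permutation of $\F^c$ at each point, so the two counts are equal. A restriction permutes the affine maps on $\cL$. In that case either $h=h^*$ and both counts are $p$, or both pairs consist of distinct affine maps and both counts are at most $1$.

\emph{The vectors.} Let $\Omega=\{0,\dots,S\}\times\F^\ell\times\F^c$. For a map $h$ from a subset of $\F^\ell$ to $\F^c$, let $\Gamma_t(h)$ be the indicator vector of the triples $(t,\zeta,h(\zeta))$. The vectors $v_j$ are
\[
\Gamma_t(\sigma_th)-\Gamma_{t-1}(h),
\]
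one for each $t=1,\dots,S$ and each view of instruction $t$. There are $Sp^{\ell-1+2c}$ of them. The target is $d=\Gamma_S(h_1)-\Gamma_0(h_0)$. Here $h_0$ and $h_1$ are constant maps on $\F^\ell$, with $Z=0$ and $Z=1$ respectively and all other registers zero. All these vectors can be written down in space $O(\ell\log p)$ without evaluating the circuit.

Add the vectors of all $Sp^{\ell-1}$ true views. The lines in one direction partition $\F^\ell$, so the sum telescopes to $\Gamma_S(\mathbf R^S)-\Gamma_0(\mathbf R^0)$. If the circuit accepts, this is $d$.

If the circuit rejects, let $\phi=\sum_{t=0}^S\Gamma_t(\mathbf R^t)$. Then~\eqref{eq:agree} says that $|\phi^\top v_j|\le1$ for all $j$. Moreover, $\mathbf R^0=h_0$, while $\mathbf R^S$ differs from $h_1$ at every point. Hence $\phi^\top d=-p^\ell$.
\end{proof}

\section{Conclusion}

Positive SDPs can be approximated in $\Ot(1/\eps)$ width-independent iterations, and this remains true when linear covering constraints are added. For deterministic algorithms in the matrix--vector model, the exponent of $1/\eps$ cannot be lowered. General matrix covering constraints admit no polylogarithmic-depth approximation unless $\mathsf{P}\subseteq\mathsf{DSPACE}(\mathrm{polylog})$.

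Two gaps remain. Theorem~\ref{thm:main} exceeds the lower bound of~\cite{DK26} by one logarithmic factor, a gap that is open for LPs as well. Also, the reduction in Theorem~\ref{thm:hard} has quasi-polynomial size, so it does not prove $\mathsf{P}$-hardness under logspace reductions. A polynomial-size reduction would give the same conclusion under the weaker assumption $\mathsf{P}\ne\mathsf{NC}$.

\begin{thebibliography}{99}\small

\bibitem{ALO16} Z.~Allen-Zhu, Y.~T. Lee and L.~Orecchia. Using optimization to obtain a width-independent, parallel, simpler, and faster positive SDP solver. SODA 2016. arXiv:1507.02259.

\bibitem{AO15} Z.~Allen-Zhu and L.~Orecchia. Using optimization to break the epsilon barrier: a faster and simpler width-independent algorithm for solving positive linear programs in parallel. SODA 2015.

\bibitem{AK07} S.~Arora and S.~Kale. A combinatorial, primal-dual approach to semidefinite programs. STOC 2007.

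\bibitem{BC92} M.~Ben-Or and R.~Cleve. Computing algebraic formulas using a constant number of registers. \emph{SIAM J. Comput.} 21, 1992.

\bibitem{Ben73} C.~H. Bennett. Logical reversibility of computation. \emph{IBM J. Res. Dev.} 17, 1973.

\bibitem{Bha97} R.~Bhatia. \emph{Matrix Analysis}. Springer, 1997.

\bibitem{Bor77} A.~Borodin. On relating time and space to size and depth. \emph{SIAM J. Comput.} 6, 1977.

\bibitem{DG03} S.~Dasgupta and A.~Gupta. An elementary proof of a theorem of Johnson and Lindenstrauss. \emph{Random Structures \& Algorithms} 22, 2003.

\bibitem{DK26} J.~Diakonikolas and G.~Kornowski. Nearly-tight oracle complexity of packing and covering linear programs. arXiv:2611.30805, 2026.

\bibitem{GKR15} S.~Goldwasser, Y.~T. Kalai and G.~N. Rothblum. Delegating computation: interactive proofs for muggles. \emph{J. ACM} 62, 2015.

\bibitem{GHR95} R.~Greenlaw, H.~J. Hoover and W.~L. Ruzzo. \emph{Limits to Parallel Computation: P-Completeness Theory}. Oxford University Press, 1995.

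\bibitem{JY11} R.~Jain and P.~Yao. A parallel approximation algorithm for positive semidefinite programming. FOCS 2011.

\bibitem{JY12} R.~Jain and P.~Yao. A parallel approximation algorithm for mixed packing and covering semidefinite programs. arXiv:1201.6090, 2012.

\bibitem{JLLPT20} A.~Jambulapati, Y.~T. Lee, J.~Li, S.~Padmanabhan and K.~Tian. Positive semidefinite programming: mixed, parallel, and width-independent. STOC 2020. Erratum in arXiv:2002.04830.

\bibitem{JLT20} A.~Jambulapati, J.~Li and K.~Tian. Robust sub-Gaussian principal component analysis and width-independent Schatten packing. NeurIPS 2020. arXiv:2006.06980.

\bibitem{KRR16} Y.~T. Kalai, R.~Raz and O.~Regev. On the space complexity of linear programming with preprocessing. ITCS 2016.

\bibitem{LN93} M.~Luby and N.~Nisan. A parallel approximation algorithm for positive linear programming. STOC 1993.

\bibitem{MRWZ16} M.~W. Mahoney, S.~Rao, D.~Wang and P.~Zhang. Approximating the solution to mixed packing and covering LPs in parallel $\Ot(\eps^{-3})$ time. ICALP 2016.

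\bibitem{Ovs26} M.~Ovsiankin. Computation and applications of Euclidean and normed representations of massive data. arXiv:2609.06329, 2026.

\bibitem{PTZ} R.~Peng, K.~Tangwongsan and P.~Zhang. Faster and simpler width-independent parallel algorithms for positive semidefinite programming. arXiv:1201.5135.

\bibitem{RS13} A.~Rakhlin and K.~Sridharan. Optimization, learning, and games with predictable sequences. NIPS 2013.

\bibitem{SV14} S.~Sachdeva and N.~K. Vishnoi. Faster algorithms via approximation theory. \emph{Found. Trends Theor. Comput. Sci.} 9, 2014.

\bibitem{TB93} P.~Tseng and D.~P. Bertsekas. On the convergence of the exponential multiplier method for convex programming. \emph{Math. Programming} 60, 1993.

\bibitem{WMMR15} D.~Wang, M.~W. Mahoney, N.~Mohan and S.~Rao. Faster parallel solver for positive linear programs via dynamically-bucketed selective coordinate descent. arXiv:1511.06468, 2015.

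\bibitem{You01} N.~E. Young. Sequential and parallel algorithms for mixed packing and covering. FOCS 2001.

\end{thebibliography}

\end{document}
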